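\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Open problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ev}{ev}

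\title{Riemannian metrics without closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the theorem of Lyusternik and Fet fails as soon as the first derivatives of the metric are allowed any modulus of continuity weaker than Lipschitz. In particular, a closed manifold of dimension different from four carries a Riemannian metric of class $C^{1,\alpha}$, for all $\alpha<1$, with no closed locally minimizing geodesic if and only if it is simply connected. The metric is obtained by concentrating curvature along closed geodesics without changing their Morse index. The construction also gives convex surfaces with curvature in every $L^p$, $p<\infty$, and no closed geodesic, and it shows that Serre's theorem fails at the same threshold.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

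A geodesic of a metric space is a curve that locally realizes the distance between its points, and it is closed if it is periodic. Every smooth Riemannian metric on a closed manifold has a closed geodesic, by the theorems of Birkhoff \cite{Bir} and Lyusternik--Fet \cite{LF}, and joins any two points by infinitely many geodesics, by a theorem of Serre \cite{Ser}. In contrast, Gruber proved that a typical convex surface has no closed geodesic at all \cite{Gru}; see \cite{RV} for related results on Alexandrov surfaces.

This note concerns the metrics lying between these two extremes. The local theory of geodesics holds down to the class $C^{1,1}$, and so does the existence of a closed geodesic (Remark \ref{r:positive}). For $C^1$ metrics, geodesics still solve the geodesic equation. The converse is false: for each $\alpha<1$, Hartman and Wintner found a $C^{1,\alpha}$ metric with a solution that is not locally minimizing \cite{HW}. We refer to \cite{SS} for a survey.

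A min-max argument only produces solutions of the equation, so it does not decide whether a $C^{1,\alpha}$ metric on a sphere must have a closed geodesic. Gruber's theorem does not decide it either. It concerns surfaces that are generic for the Hausdorff distance, and their curvature is singular with respect to area \cite{Zam}. We know of no earlier example of a $C^1$ metric without closed geodesics on a closed manifold. For smooth metrics, by comparison, there are always infinitely many on $S^2$ \cite{Ban,Fra}, and the same has recently been announced for spheres and for simply connected manifolds of higher dimension \cite{Ope,CGP}.

We show that $C^{1,1}$ is the exact threshold. Let $\omega$ be any modulus of continuity with $\omega(t)/t\to\infty$ as $t\to0$. Then \emph{every closed simply connected manifold of dimension $n\ge2$, $n\neq4$, carries a metric of class $C^{1,\omega}$, with curvature in $L^p$ for all $p<\infty$, that has no closed geodesic} (Theorem \ref{t:main}). Simple connectedness is necessary. On $S^2$ the curvature can be taken non-negative (Corollary \ref{c:convex}). One can also arrange that two prescribed points are joined by exactly one geodesic (Theorem \ref{t:serre}).

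For $\omega(t)=t\log(1/t)$, Osgood's criterion shows that these metrics have a well-defined geodesic flow. This flow does have periodic orbits, but none of them is locally minimizing.

\subsection{Focusing and bifurcation}

We illustrate the mechanism on an orientable surface. Let $\gamma$ be a closed geodesic of length $\ell$, with second variation $\int(V'^2-KV^2)\,dt$. By changing the metric in a thin strip, one can add any smooth function $S(t)$ to the curvature $K$ along $\gamma$, and the change is small in $C^{1,\alpha}$ however large $S$ is. If $S$ is close to a large multiple $m\delta_0$ of a Dirac mass, then $\gamma$ acquires two nearby conjugate points, and it stops minimizing at a small scale.

The difficulty is that this may raise the index of $\gamma$, and then new closed geodesics bifurcate from it. Take $K=1$ and $\ell<2\pi$, so that the index is one. The perturbed form is degenerate exactly when $m=-2\tan(\ell/2)$. No positive $m$ has this property if $\ell<\pi$, but one does if $\ell>\pi$.

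The remedy is to lower the curvature along $\gamma$ first, until the largest negative eigenvalue almost vanishes. After this preparation, a Dirac mass of any size leaves the index unchanged. New closed geodesics may still appear near the iterates of $\gamma$, but they are about twice as long or more, so we can proceed by induction on the length.

\subsection{Manifolds of dimension four}

The procedure does not apply to closed geodesics of index zero, so we must start from a smooth metric having none. We build one from a Morse function without critical points of index one. In dimension four this covers $S^4$, $\mathbb{CP}^2$, $S^2\times S^2$ and their connected sums. We do not know whether it covers all simply connected manifolds, and we leave this case unsettled.

\begin{problem}
Does every closed simply connected four-manifold carry a $C^1$ metric without closed geodesics?
\end{problem}

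\subsection*{Structure of the paper}
Section \ref{s:prelim} fixes the notation. In Section \ref{s:remove} we remove the closed geodesics of a smooth metric all of whose geodesics are unstable. Such metrics are constructed in Section \ref{s:example}, which completes the proof of the main theorem. Section \ref{s:serre} deals with geodesics between two points.

\section{Geodesics and index forms}\label{s:prelim}

Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge2$, and norms of tensors are computed in a fixed finite atlas. We fix a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ with $\omega(t)\to0$ and $\omega(t)/t\to\infty$ as $t\to0$. A tensor is of class $C^{1,\omega}$ if it is $C^1$ and its first derivatives have a multiple of $\omega$ as a modulus of continuity.

Let $\cE$ be the Fr\'echet space of symmetric $2$-tensors whose $C^{1,\omega}$ norm and $W^{2,p}$ norms, $p\in\N$, are all finite. Let $\cM\subset\cE$ be the open subset of positive definite tensors. A metric in $\cM$ is $C^{1,\alpha}$ for all $\alpha<1$, and its curvature is in $L^p$ for all $p<\infty$. Closed subsets of $\cM$ are Baire spaces.

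Suppose that smooth tensors $h_j$ are bounded in $C^2$, tend to zero in $C^1$, and have supports whose volume tends to zero. Then $h_j\to0$ in $\cE$. This is clear for the Sobolev norms, and for every $\delta>0$ we have
\begin{equation}\label{e:interp}
\frac{|\partial h_j(x)-\partial h_j(y)|}{\omega(|x-y|)}\le C\sup_{t\le\delta}\frac{t}{\omega(t)}+\frac{2\|h_j\|_{C^1}}{\omega(\delta)}.
\end{equation}

A \emph{geodesic} of a continuous metric $g$ is a curve $c$ such that, locally, $d_g(c(s),c(t))=|s-t|$. For smooth $g$ these are the usual geodesics, with unit speed. For $L\in\N$, let $\cZ_L$ be the set of continuous metrics having a closed geodesic, with a period at most $L$, that is minimizing on every interval of length $1/L$.

\begin{lemma}\label{l:closed}
A continuous metric has a closed geodesic if and only if it belongs to some $\cZ_L$. Each $\cZ_L$ is closed under uniform convergence of metrics.
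\end{lemma}

\begin{proof}
The first claim follows from the compactness of the circle. If $g_j\to g$ uniformly, then $d_{g_j}\to d_g$ uniformly. The periods of the corresponding geodesics lie in $[1/L,L]$, and the Arzel\`a--Ascoli theorem gives a periodic limit $c$ with $d_g(c(s),c(t))=|s-t|$ for $|s-t|\le1/L$.
\end{proof}

\begin{remark}\label{r:positive}
If $M$ is not simply connected, a shortest non-contractible loop is a closed geodesic, for any continuous metric.

If $g$ is $C^{1,1}$, approximate it uniformly by smooth metrics that are bounded in $C^2$. Their injectivity radii are bounded below \cite{Che}, and min-max over a fixed family of loops gives them closed geodesics of bounded length. Hence they lie in a single $\cZ_L$, and so does $g$.

If $g$ is only $C^1$, a $C^1$ approximation gives in the same way a periodic solution of the geodesic equation, with no control on its minimality.
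\end{remark}

\subsection{Second variation}

Let now $g$ be smooth, with curvature tensor $\Rm$. Along a geodesic $c$, let $R$ be the symmetric endomorphism defined by $\langle RV,V\rangle=\Rm(V,\dot c,\dot c,V)$. Let $S$ be a bounded field of symmetric endomorphisms of the normal bundle of $c$, extended by $S\dot c=0$. For an $H^1$ vector field $V$ along $c$ we set
\[
I^S(V)=\int\Big(|V'|^2-\langle(R+S)V,V\rangle\Big)\,dt .
\]
The \emph{index form} is $I=I_c=I^0$. The tangential part of $V$ gives a non-negative contribution.

An arc of $c$ is \emph{unstable} if $I(V)<0$ for some $V$ vanishing at its endpoints, and \emph{stable} otherwise. An unstable arc is not minimizing. We call $c$ \emph{$r$-stable} if all its arcs of length at most $r$ are stable.

For a closed geodesic with a given period, the index and the nondegeneracy of $I^S$ refer to periodic normal fields. The form is nondegenerate of index $i$ exactly when its eigenvalues satisfy $\lambda_i<0<\lambda_{i+1}$. By the min-max principle, this holds if it is negative definite on a subspace of dimension $i$ and coercive on a closed subspace of codimension $i$.

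A closed geodesic taken with its least period is \emph{prime}. We identify prime closed geodesics that differ by a reparametrization, and we set
\[
\cN_r(g,b)=\{\text{$r$-stable prime closed geodesics of $g$ of length at most $b$}\}.
\]
Two geodesics \emph{overlap} if they share a nontrivial arc. Otherwise they meet only at isolated pairs of times. Likewise, a prime closed geodesic has finitely many self-intersections.

We will use the bumpy metric theorem \cite{Abr,Ano}: the smooth metrics all of whose closed geodesics are nondegenerate are dense in the $C^\infty$ topology. Such a metric is called \emph{bumpy}, and it has finitely many closed geodesics below any given length.

\section{Removing closed geodesics}\label{s:remove}

\begin{definition}
We denote by $\cU$ the set of smooth metrics on $M$ such that
\begin{itemize}
\item[(U1)] every geodesic $c:\R\to M$ has an unstable arc;
\item[(U2)] every prime closed geodesic has positive index.
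\end{itemize}
If $M=S^2$, we denote by $\cU^+$ the set of smooth metrics with positive curvature.
\end{definition}

The arguments of Bonnet and Synge show that $\cU^+\subset\cU$.

\begin{theorem}\label{t:generic}
The metrics without closed geodesics form a residual subset of the closure of $\cU$ in $\cM$. If $M=S^2$, the same is true for the closure of $\cU^+$.
\end{theorem}

A uniform limit of metrics in $\cU^+$ has non-negative curvature in the sense of Alexandrov. His realization theorem \cite{Ale} then gives the following complement to Gruber's result.

\begin{corollary}\label{c:convex}
There is a closed convex surface without closed geodesics whose intrinsic metric is of class $C^{1,\omega}$ and has curvature in $L^p$ for all $p<\infty$.
\end{corollary}

A smooth metric with $\cN_{1/L}(g,L)=\emptyset$ does not belong to $\cZ_L$. By Lemma \ref{l:closed}, Theorem \ref{t:generic} therefore reduces to the next statement, whose proof takes the rest of the section.

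\begin{proposition}\label{p:dense}
Let $r,L>0$. Every $g\in\cU$ is a limit in $\cE$ of metrics $g'\in\cU$ with $\cN_r(g',L)=\emptyset$. If $g\in\cU^+$, one can take $g'\in\cU^+$.
\end{proposition}

\subsection{Perturbations in a thin tube}\label{s:tube}

We use the perturbation familiar from the generic theory of geodesic flows, see \cite{KT,CP,Vis}. Here, however, the change of curvature is not assumed to be small.

Let $\gamma$ be a prime closed geodesic of length $\ell$ of a smooth metric $g$. Let $F\subset\R/\ell\Z$ be a non-empty finite set containing all its self-intersection times. Let $S$ be a smooth field of symmetric endomorphisms of the normal bundle that vanishes near $F$. We always assume that either $S\ge0$ everywhere or $S\le0$ everywhere.

Take Fermi coordinates $(t,x)$, $x\in\R^{n-1}$, on an embedded tube around $\gamma(\supp S)$ that meets $\gamma$ only along $\{x=0\}$. Fix a smooth function $\beta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\eps>0$ put
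\[
\eta_\eps(x)=\beta\Big(\frac{\log|x|}{\log\eps}\Big),\qquad g_\eps=g-\eta_\eps(x)\,\langle S(t)x,x\rangle\,dt^2 .
\]
Thus $\eta_\eps=1$ for $|x|\le\eps^2$, $\eta_\eps=0$ for $|x|\ge\eps$, and
\begin{equation}\label{e:cutoff}
|x|\,|\partial\eta_\eps|+|x|^2\,|\partial^2\eta_\eps|\le C/|\log\eps|.
\end{equation}

\begin{lemma}\label{l:tube}
The metrics $g_\eps$ tend to $g$ in $\cE$ as $\eps\to0$. The curve $\gamma$ is a geodesic of $g_\eps$, with index form $I^S$. Moreover, uniformly on $M$,
\begin{equation}\label{e:curv}
\Rm_{g_\eps}=\Rm_g+\eta_\eps\,\mathcal S+o(1),
\end{equation}
where $\mathcal S$ is a continuous tensor supported in the tube, independent of $\eps$, such that $\mathcal S(V,\dot\gamma,\dot\gamma,V)=\langle SV,V\rangle$ along $\gamma$. If $g\in\cU^+$ and $R+S>0$ on the normal bundle, then $g_\eps\in\cU^+$ for small $\eps$.
\end{lemma}

\begin{proof}
Let $h=-\langle S(t)x,x\rangle dt^2$. By \eqref{e:cutoff} we have $|\eta_\eps h|\le C|x|^2$, $|\partial(\eta_\eps h)|\le C|x|$ and $\partial^2(\eta_\eps h)=\eta_\eps\partial^2h+o(1)$. Convergence in $\cE$ follows from \eqref{e:interp}. The $1$-jet of the metric along $\gamma$ is unchanged, so $\gamma$ remains a geodesic.

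In coordinates, the curvature tensor is a linear expression in the second derivatives of the metric, plus a smooth function of its $1$-jet. Let $\mathcal S$ be this linear expression evaluated on $\partial^2h$, and cut off away from $\{x=0\}$. This gives \eqref{e:curv}. Along $\gamma$ we have $\mathcal S(\partial_i,\partial_t,\partial_t,\partial_j)=-\frac12\partial_i\partial_jh_{tt}=S_{ij}$, and $\eta_\eps=1$, which identifies the index form.

Finally, on a surface, the curvature of $g_\eps$ on the support of the perturbation is $R(t)+\eta_\eps S(t)+o(1)$, and $R+\eta_\eps S\ge\min(R,R+S)$.
\end{proof}

Let $\eps_j\to0$, and let $c_j$ be geodesics of $g_{\eps_j}$. The Christoffel symbols converge uniformly, so a subsequence of $c_j$ converges in $C^1_{\rm loc}$ to a geodesic $c$ of $g$. If the $c_j$ have periods $T_j\to T<\infty$, then $c$ is $T$-periodic, and $T>0$ because $c$ is not constant. We write $Q$ for the larger of the two forms $I$ and $I^S$ along $\gamma$.

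\begin{lemma}\label{l:limit}
Let $V$ be a smooth field along $c$, either compactly supported or $T$-periodic. There are fields $V_j$ along $c_j$, with the same support or $T_j$-periodic respectively, such that
\begin{itemize}
\item[(a)] $I_{c_j}(V_j)\to I_c(V)$, if $c$ does not overlap $\gamma$;
\item[(b)] $\limsup_j I_{c_j}(V_j)\le Q(V)$, if $c=\gamma$.
\end{itemize}
Conclusion {\rm(a)} holds for every $c$ if the $g_{\eps_j}$ are replaced by smooth metrics converging to $g$ in $C^2$.
\end{lemma}

\begin{proof}
Embed $M$ in a Euclidean space, and let $V_j(t)$ be the projection on $T_{c_j(t)}M$ of $V(t)$, or of $V(tT/T_j)$ in the periodic case. By \eqref{e:curv},
\[
I_{c_j}(V_j)=I_c(V)-\int\eta_{\eps_j}(c_j(t))\,\mathcal S(V,\dot c,\dot c,V)\,dt+o(1).
\]
In case (a), $c(t)$ lies off $\gamma$ for almost every $t$, so the integral tends to zero by dominated convergence. In case (b), the integrand is $\langle SV,V\rangle$ times a number in $[0,1]$, and $S$ has a sign. For $C^2$ convergence the integral is absent.
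\end{proof}

\begin{lemma}\label{l:class}
The set $\cU$ is $C^2$-open among smooth metrics, and so is the condition $\cN_r(g,b)=\emptyset$. If $g\in\cU$ and $I^S$ has positive index, then $g_\eps\in\cU$ for small $\eps$.
\end{lemma}

\begin{proof}
We start with the last claim. Suppose that $g_{\eps_j}\notin\cU$ for some sequence $\eps_j\to0$. Then there are geodesics $c_j$ that either have no unstable arc, or are closed of index zero with period $T_j$. In the second case, all arcs of length less than $T_j$ are stable. After passing to a subsequence and reparametrizing, $c_j$ converges to a geodesic $c$ that either does not overlap $\gamma$ or equals $\gamma$. Note that $Q$ has positive index.

Assume that the $c_j$ are closed and $T_j\to T<\infty$. By iterating a negative field on the underlying prime geodesic, we get a $T$-periodic $V$ with $I_c(V)<0$, or with $Q(V)<0$ if $c=\gamma$. By Lemma \ref{l:limit}, $c_j$ has positive index for large $j$, a contradiction.

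In the remaining cases, the $c_j$ are $r_j$-stable with $r_j\to\infty$. If $c$ does not overlap $\gamma$, then (U1) gives a compactly supported $V$ with $I_c(V)<0$. If $c=\gamma$, we get a compactly supported $V$ with $Q(V)<0$ by cutting off a negative periodic field after many periods. Again Lemma \ref{l:limit} gives a contradiction.

The same argument, for sequences converging in $C^2$, proves that $\cU$ is open. It also shows that a limit of $r$-stable closed geodesics of length at most $b$ is $r$-stable and has a period at most $b$, which gives the remaining claim.
\end{proof}

The next lemma rules out bifurcation. It is a non-resonance argument of the kind introduced by Dolph \cite{Dol}.

\begin{lemma}\label{l:unique}
Assume that $I$ and $I^S$ are nondegenerate and have the same index. Let $c_j$ be closed geodesics of $g_{\eps_j}$ converging to $\gamma$, with periods $T_j\to\ell$. Then $c_j$ is a reparametrization of $\gamma$ for large $j$.
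\end{lemma}

\begin{proof}
For large $j$, the curve $c_j$ is the image under the normal exponential map of a section $x_j$ of the normal bundle of $\gamma$, and $x_j\to0$ in $C^1$. In Fermi coordinates, with $x^0=t$ and $v=(1,x')$, the graph of $x$ is an unparametrized geodesic when
\[
(x^i)''=-\Gamma^i_{ab}v^av^b+(x^i)'\,\Gamma^0_{ab}v^av^b .
\]
The Christoffel symbols of $g_\eps$ are $O(|x|)$, uniformly in $\eps$. By \eqref{e:cutoff},
\[
\Gamma^i_{00}=\big((R+\eta_\eps S)x\big)^i+O(|x|^2)+O(|x|/|\log\eps|).
\]
Setting $\theta_j(t)=\eta_{\eps_j}(x_j(t))\in[0,1]$, we obtain, uniformly in $t$,
\[
x_j''+(R+\theta_jS)x_j=o(1)\,|x_j| .
\]

Suppose that $x_j\not\equiv0$ along a subsequence. The sections $x_j/\max|x_j|$ are bounded in $C^2$. We may assume that they converge in $C^1$ to some $y\not\equiv0$, and that $\theta_j$ converges weakly to a measurable function $\theta$ with values in $[0,1]$. Then $y''+(R+\theta S)y=0$, so $I^{\theta S}$ is degenerate.

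Since $S$ has a sign, each eigenvalue of $I^{\theta S}$ lies between the corresponding eigenvalues of $I$ and $I^S$. These are non-zero and have the same sign, a contradiction.
\end{proof}

\subsection{Focusing with constant index}

\begin{lemma}\label{l:spectral}
Assume that $\gamma$ is nondegenerate, of index $i\ge1$, and let $r>0$. There are smooth fields $S_1\le0$ and $S_2\ge0$, vanishing near $F$, such that:
\begin{itemize}
\item[(i)] $I^{S_1}$ and $I^{S_1+S_2}$ are nondegenerate of index $i$;
\item[(ii)] $I^{S_1+S_2}(V_0)<0$ for a field $V_0$ supported in an arc shorter than $\min(r,\ell)$;
\item[(iii)] if $R>0$ on the normal bundle, then $R+S_1>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H$ be the space of periodic normal $H^1$ fields, with norm $\|\cdot\|$. Put $P=R$ if $R>0$ everywhere, and $P=\mathrm{Id}$ otherwise. The problem $-V''-RV=\lambda PV$ has eigenvalues
\[
\lambda_1\le\dots\le\lambda_i<0<\lambda_{i+1}\le\cdots,
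\]
with eigenfields $\varphi_k$ that we take orthonormal for $\int\langle P\cdot,\cdot\rangle$. If $P=R$, then $\lambda_1\ge-1$. Let $H_-$ be the span of $\varphi_1,\dots,\varphi_i$, and let $H_+$ be its orthogonal complement in $H$ for this product. There is $\kappa>0$ such that $I(V)\ge\kappa\|V\|^2$ on $H_+$.

Choose $t_0\notin F$ and a normal vector $e$ at $\gamma(t_0)$ such that the functional $\ev(V)=\langle V(t_0),e\rangle$ satisfies $\ev(\varphi_i)=1$. The closed subspace
\[
W=\{V-\ev(V)\varphi_i \mid V\in H_+\}\subset\ker\ev
\]
has codimension $i$ in $H$. For $0<s<|\lambda_i|$, the form $I^{-sP}$ is negative definite on $H_-$. For $V\in H_+$ we have
\[
I^{-sP}\big(V-\ev(V)\varphi_i\big)\ge\kappa\|V\|^2+(\lambda_i+s)\ev(V)^2 .
\]
We fix $s$ so close to $|\lambda_i|$ that the right-hand side is at least $\frac\kappa2\|V\|^2$. Then $I^{-sP}$ is coercive on $W$.

Since $\ev$ vanishes on $W$, the form
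\[
J_m=I^{-sP}-m\ev^2
\]
is negative definite on $H_-$ and coercive on $W$ \emph{for every} $m\ge0$. Fix $V_0\in H$, supported in an arc shorter than $\min(r,\ell)$, with $\ev(V_0)=1$. Then fix $m$ such that $J_m(V_0)<0$.

Now let $S_1=-s\chi P$, where $\chi$ is a smooth function with values in $[0,1]$ that vanishes near $F$ and equals $1$ off a set of small measure. Let $S_2=m\rho\,e\otimes e$, where $e$ is extended by parallel transport, and $\rho\ge0$ is a smooth function of integral one supported close to $t_0$.

The space $H$ embeds in $C^{1/2}$. Hence $I^{S_1}$ and $I^{S_1+S_2}$ can be made arbitrarily close to $J_0$ and $J_m$ in the norm of quadratic forms on $H$. They are then negative definite on $H_-$ and coercive on $W$, and the second is negative on $V_0$. This proves (i) and (ii). If $P=R$, then $s<1$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:dense}]
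Consider the following condition on $g\in\cU$:
\begin{equation}\label{e:H}
\text{$\cN_r(g,b)$ is finite, and its elements are nondegenerate and longer than $b/2$.}
\end{equation}
Assume \eqref{e:H}, write $\cN=\cN_r(g,b)$, and take $\gamma\in\cN$. We include in $F$ the times at which $\gamma$ meets the other elements of $\cN$. For small $\eps$ we then have $g_\eps=g$ near each of them.

Let $S$ be such that $I^S$ is nondegenerate with the same index as $I$. We claim that, for small $\eps$,
\begin{equation}\label{e:inclusion}
\cN_r(g_\eps,b)\subset\cN .
\end{equation}
Otherwise there are $c_j\in\cN_r(g_{\eps_j},b)\setminus\cN$, with $\eps_j\to0$, that converge to a closed geodesic $c$ of $g$ and have periods $T_j\to T\le b$. Either $c$ overlaps $\gamma$, or it is $r$-stable by Lemma \ref{l:limit}(a). In both cases $c$ is an iterate of some $\gamma'\in\cN$. As $\gamma'$ is longer than $b/2$, its length is $T$. We apply Lemma \ref{l:unique} to $\gamma'$, with $S=0$ if $\gamma'\ne\gamma$. It gives $c_j=\gamma'$ for large $j$, a contradiction.

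By \eqref{e:inclusion} and Lemma \ref{l:class}, $g_\eps$ belongs to $\cU$ and again satisfies \eqref{e:H}.

The index of $\gamma$ is positive by (U2), so Lemma \ref{l:spectral} provides $S_1$ and $S_2$. We perturb $g$ using $S_1$, and then we perturb the resulting metric using $S_2$. Both steps are allowed by (i). After the second one, $\gamma$ is not $r$-stable by (ii), so the set $\cN_r(\cdot,b)$ has lost an element. Repeating this finitely many times, we approximate $g$ in $\cE$ by metrics $g'\in\cU$ with $\cN_r(g',b)=\emptyset$.

Now let $g\in\cU$ be arbitrary. We have $\cN_r(g,b)=\emptyset$ for some small $b>0$. By Lemma \ref{l:class}, this remains true for a nearby bumpy metric in $\cU$, which therefore satisfies \eqref{e:H} with $2b$ in place of $b$. By the above, an arbitrarily small perturbation has $\cN_r(\cdot,2b)=\emptyset$. After finitely many such doublings we pass the length $L$.

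If $g\in\cU^+$, all the perturbations stay in $\cU^+$, by (iii) and Lemma \ref{l:tube}.
\end{proof}

\section{Metrics with only unstable geodesics}\label{s:example}

Theorem \ref{t:generic} has content only when $\cU$ is non-empty. The round metric settles this for spheres. In general, the idea is to make the level sets of a Morse function strictly convex, except near the critical points. There the core of each handle is shaped as an almost complete round sphere, so that a geodesic turning back in it must have conjugate points.

\begin{proposition}\label{p:morse}
If $M$ admits a Morse function without critical points of index one, then $\cU\ne\emptyset$.
\end{proposition}

\begin{proof}
Given a smooth metric and a function $f$, we call a non-zero vector $v$ a \emph{top vector} if $df(v)=0$ and $\Hess f(v,v)\le0$. If $f\circ c$ has a local maximum at $t$ along a geodesic $c$, then $\dot c(t)$ is a top vector. We recall that, when $df(v)=0$,
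\begin{equation}\label{e:conformal}
\Hess_{e^{2u}g}f(v,v)=\Hess_gf(v,v)+g(\nabla u,\nabla f)\,g(v,v).
\end{equation}

\emph{Step 1: the model.} Let $2\le k\le n$. On $S^k\times\R^{n-k}$, with points $(x,y)$, let $\bar g$ be the product of the unit round metric and the Euclidean one, and let $g_*=e^{2|y|^2}\bar g$. Write $x=(x',z)\in\R^k\times\R$. For a constant $B>0$ define
\[
\Phi=z+B|y|^2,\qquad \Psi=\tfrac14|y|^2-\log(1+z).
\]
The function $\Psi$ is proper on $\{z>-1\}$. Since $|\nabla z|^2=1-z^2$ on $S^k$, we have
\begin{equation}\label{e:psi}
\bar g(\nabla\Psi,\nabla\Phi)=B|y|^2-(1-z)=\Phi-1 .
\end{equation}

Let $\mathcal O$ be the set of non-zero vectors whose $g_*$-geodesic has an embedded unstable arc that passes through the base point and is contained in $\{\Psi<3\}$. This set is open and does not depend on $B$.

It contains the compact set $\mathcal K$ of unit vectors tangent to $S^k\times\{0\}$ at points with $z\ge0$. Indeed, $S^k\times\{0\}$ is a totally geodesic unit sphere. A great circle spends a time less than $\pi/2$ in $\{z\le-9/10\}$. So it has an arc of length $3\pi/2$ through the base point, on which $\Psi<\log10<3$. This arc is embedded, and it is unstable because $k\ge2$.

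Let $v=(v_1,v_2)$ be a top vector of $\Phi$ for $g_*$, with $\bar g(v,v)=1$. The Hessian of $z$ on $S^k$ is $-z$ times the metric, so \eqref{e:conformal} gives
\[
2B|v_2|^2+4B|y|^2\le z|v_1|^2\le1 .
\]
Thus $v_1\neq0$, $z\ge0$, and $|v_2|,|y|\le B^{-1/2}$. These vectors approach $\mathcal K$ as $B\to\infty$. We fix $B$ so large that, for every $k$, all top vectors of $\Phi$ lie in $\mathcal O$.

\emph{Step 2: inserting the model.} Let $f$ be the given Morse function. Near a critical point of index $k\ge2$ and value $a$, write $f=a-|\xi|^2+|\zeta|^2$. For small $\delta>0$, the map
\[
\xi=\frac{\delta\,x'}{\sqrt{1+z}},\qquad \zeta=\delta\sqrt B\,y
\]
embeds a neighborhood of the closure of $\Omega=\{\Psi<5\}$ into this chart, and
\[
f=a+\delta^2(\Phi-1).
\]
We do this, with disjoint images, at all critical points other than the local minima. Let $g_0$ be a smooth metric on $M$ that equals $g_*$ on each $\Omega$.

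Let $\vartheta$ be a smooth nondecreasing function that vanishes exactly on $(-\infty,3]$ and equals $1$ on $[4,\infty)$. Define $w=a+\vartheta(\Psi)(f-a)$ on each $\Omega$, and $w=f$ elsewhere. By \eqref{e:psi}, on $\Omega$ we have
\[
g_0(\nabla w,\nabla f)=\vartheta(\Psi)\,|\nabla f|^2+\vartheta'(\Psi)\,e^{-2|y|^2}(f-a)^2 .
\]
Hence $g_0(\nabla w,\nabla f)\ge0$ on $M$. Outside the sets $\Omega$, it vanishes only at the local minima of $f$, where there are no top vectors.

Set $g=e^{2\mu w}g_0$ with $\mu>0$. By \eqref{e:conformal}, every top vector of $f$ for $g$ is one for $g_0$. The unit top vectors for $g_0$ based outside the sets $\Omega$ form a compact set, on which $g_0(\nabla w,\nabla f)>0$. For large $\mu$, none of them is a top vector for $g$.

Therefore all top vectors for $g$ are top vectors of one of the models, and belong to $\mathcal O$. On $\{\Psi<3\}$ the metric $g$ is a constant multiple of $g_*$. We have proved:
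\begin{itemize}
\item[$(*)$] if $c:\R\to M$ is a geodesic of $g$ and $f\circ c$ has a local maximum at $t$, then $c$ has an embedded unstable arc that contains the time $t$ and lies in one of the sets $\Omega$.
\end{itemize}

\emph{Step 3: conclusion.} On a closed geodesic $f$ attains its maximum. The arc given by $(*)$ is embedded, hence shorter than the least period. This proves (U2).

For an arbitrary geodesic $c$, choose $t_j$ with $f(c(t_j))\to\sup f\circ c$. A subsequence of $c(t_j+\cdot)$ converges to a geodesic along which $f$ attains its maximum. This geodesic has an unstable arc by $(*)$, and so does $c$ by Lemma \ref{l:limit}. This proves (U1).
\end{proof}

\begin{theorem}\label{t:main}
If $M$ admits a Morse function without critical points of index one, then $\cM$ contains a metric without closed geodesics. In particular, for $n\ne4$, such a metric exists if and only if $M$ is simply connected.
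\end{theorem}

\begin{proof}
The first claim follows from Proposition \ref{p:morse}, Theorem \ref{t:generic} and Baire's theorem. Simple connectedness is necessary by Remark \ref{r:positive}.

Conversely, let $M$ be simply connected. If $n\le3$, then $M$ is a sphere, by Perelman's theorem when $n=3$ \cite{MT}. If $n\ge5$, then $M$ has a Morse function without critical points of index one by Smale's handle trading, see \cite[Theorem 8.1]{Mil}, applied to the complement of a ball.
\end{proof}

\section{Points joined by a single geodesic}\label{s:serre}

The same perturbations can be applied to geodesics with fixed endpoints. They remove all of them but one, in contrast with Serre's theorem.

\begin{theorem}\label{t:serre}
Assume that $M$ admits a Morse function without critical points of index one, and let $q_0\ne q_1$ be points of $M$. Then $\cM$ contains a metric without closed geodesics for which $q_0$ and $q_1$ are joined by exactly one geodesic.
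\end{theorem}

\begin{proof}
We call \emph{chord} a geodesic arc from $q_0$ to $q_1$. For a smooth metric, its index and nondegeneracy refer to normal fields vanishing at the endpoints. A chord is \emph{clean} if it passes through neither $q_0$ nor $q_1$ at an interior time.

A clean chord $\gamma$ has finitely many self-intersections. Any chord or complete geodesic that overlaps it contains it as a subarc, and if that geodesic is closed, then $\gamma$ is shorter than its least period.

The construction of Section \ref{s:tube} applies to a clean chord, with the endpoints included in $F$. Lemmas \ref{l:tube}, \ref{l:limit}, \ref{l:unique} and \ref{l:spectral} hold with the same proofs, periodic fields being replaced by fields vanishing at the endpoints. We use Lemma \ref{l:limit}(b) only for fields supported in the interior of $\gamma$.

Let $\cV$ be the set of metrics $g\in\cU$ that have exactly one stable chord $\sigma$, and for which $\sigma$ is nondegenerate.

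\emph{Step 1: $\cV$ is not empty.} Take $g$ and $f$ from the proof of Proposition \ref{p:morse}. Let $D$ be a component of a sublevel set of $f$ around a local minimum. We take it disjoint from the sets $\Omega$, and of diameter less than the injectivity radius. After pulling back by a diffeomorphism, we may assume that $q_0,q_1\in D$.

A chord contained in $D$ is shorter than the injectivity radius, so it is the minimizing chord, which is stable and nondegenerate. On any other chord, $f$ attains its maximum at an interior time. The unstable arc given by $(*)$ avoids $q_0$ and $q_1$, so it is a subarc of the chord. Thus $g\in\cV$.

\emph{Step 2: $\cV$ is preserved.} Let $g\in\cV$. Let $\gamma$ be either a prime closed geodesic missing $q_0$, or a clean chord other than $\sigma$. In both cases $\gamma$ does not overlap $\sigma$, and we include their intersection times in $F$. Assume that $I^S$ has positive index. We claim that $g_\eps\in\cV$ for small $\eps$.

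Since $g_\eps=g$ near $\sigma$, this chord remains stable and nondegenerate. Suppose that, for some $\eps_j\to0$, there are geodesics $c_j$ that violate (U1) or (U2), or are stable chords other than $\sigma$. Pass to a limit $c$, centering the chords at their midpoints if their lengths diverge.

If $\gamma$ is a chord and $c$ overlaps it, then $c$ contains $\gamma$. By Lemma \ref{l:limit}(b), $c_j$ has an unstable arc, shorter than its period in the closed case, which is impossible. Otherwise, the proof of Lemma \ref{l:class} excludes every case except that of chords $c_j$ of bounded length. In that case $c$ is a chord that does not overlap $\gamma$, so it is stable by Lemma \ref{l:limit}(a). Hence $c=\sigma$, and Lemma \ref{l:unique} with $S=0$ gives $c_j=\sigma$, a contradiction.

The same argument, with the inverse function theorem in place of Lemma \ref{l:unique}, shows that $\cV$ is $C^2$-open among smooth metrics.

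\emph{Step 3: general position.} Every smooth metric is a $C^\infty$ limit of bumpy metrics for which $q_0$ lies on no closed geodesic, and all chords are clean and nondegenerate. It suffices to show that, for a bumpy metric, these properties hold for almost every pair of endpoints. One then pulls back by a diffeomorphism close to the identity.

There are countably many closed geodesics, and nondegeneracy follows from Sard's theorem. For cleanness, let $\Lambda$ be the set of unit vectors whose geodesic returns to its base point. A non-closed geodesic has countably many self-intersection times, so its orbit meets $\Lambda$ at countably many times. By Fubini's theorem and the invariance of the Liouville measure, $\Lambda$ is negligible.

Hence, for almost every $q_0$, the geodesics that leave $q_0$ and return to it cover a negligible subset of $M$. If $q_1$ is outside this subset, no chord passes through $q_0$ at an interior time. The same applies with the two points exchanged.

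\emph{Step 4: conclusion.} Let $\mathcal X$ be the closure of $\cV$ in $\cM$. We run the proof of Proposition \ref{p:dense}, choosing the bumpy metrics as in Step 3. By Step 2 it stays within $\cV$. So each $\cZ_L$ is nowhere dense in $\mathcal X$.

Fix a background distance on $M$. Let $\cZ_L'$ be the set of metrics having two chords with the following properties: they have length at most $L$, they are minimizing on all subarcs of length at most $1/L$, and their constant speed parametrizations on $[0,1]$ are at uniform distance at least $1/L$. As in Lemma \ref{l:closed}, $\cZ'_L$ is closed, and a metric with two distinct chords belongs to some $\cZ'_L$.

Let $g\in\cV$ be as in Step 3. It has finitely many chords of length at most $L$, and no two of them overlap. For each such chord $\gamma\ne\sigma$ in turn, we apply the two perturbations of Lemma \ref{l:spectral} with $r=1/L$. We include in $F$ the times at which $\gamma$ meets $\sigma$ or another of these chords.

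By Step 2 the metric stays in $\cV$. By compactness and Lemma \ref{l:unique}, the set of chords of length at most $L$ does not change. In the end, each of them except $\sigma$ has an unstable arc of length at most $1/L$, so the metric is not in $\cZ'_L$. Therefore $\cZ'_L$ is nowhere dense in $\mathcal X$.

By Baire's theorem, some metric in $\mathcal X$ avoids all the sets $\cZ_L$ and $\cZ'_L$. It has no closed geodesic and at most one chord, and a shortest path from $q_0$ to $q_1$ is a chord.
\end{proof}

\end{document}
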